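\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\rarrow}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Modl}{{\operatorname{\mathsf{--Mod}}}}
\newcommand{\Contra}{{\operatorname{\mathsf{--Contra}}}}
\newcommand{\Hot}{\mathsf{Hot}}
\newcommand{\Ab}{\mathsf{Ab}}
\newcommand{\proj}{\mathsf{proj}}
\newcommand{\sop}{\mathsf{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\shift}{\mathit{shift}}
\newcommand{\R}{\mathfrak R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\boZ}{\mathbb Z}
\newcommand{\tG}{\widetilde\Gamma}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
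\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Pure-injectivity of cosilting objects in triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove that every cosilting object of a compactly generated
triangulated category is pure-injective, so the heart of the associated
t-structure is a Grothendieck category.
 No boundedness condition, enhancement, or set-theoretic hypothesis is
needed.
 The same holds for partial cosilting objects, and also in the derived
category of any Grothendieck category and in the homotopy category of
projective modules over any ring.
 In an arbitrary triangulated category with products and coproducts,
either all cosilting objects are pure-injective or none is.
 As an application, an abelian category with an injective cogenerator
is Grothendieck whenever it is derived equivalent to a Grothendieck
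category.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

 The structure theory of infinitely generated cotilting modules rests
on a theorem of Bazzoni~\cite{Baz}, according to which every cotilting
module of injective dimension at most one is pure-injective.
 \v S\v tov\'\i\v cek~\cite{Sto} extended this theorem to cotilting
modules of any finite injective dimension.
 Pure-injectivity was subsequently established for cosilting modules by
Breaz and Pop~\cite{BP}, for cosilting bounded complexes of injective
modules by Marks and Vit\'oria~\cite{MV}, and for $1$-cotilting objects
of Grothendieck categories by \v Coupek and
\v S\v tov\'\i\v cek~\cite{CS}.

 A common framework for all these objects was proposed by Psaroudakis
and Vit\'oria~\cite{PV} and by Nicol\'as, Saor\'\i n, and
Zvonareva~\cite{NSZ}.
 An object $C$ of a triangulated category $\sT$ is called
\emph{cosilting} if the two classes
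\begin{align*}
 {}^{\perp_{<0}}C&=\{\,Y\in\sT\mid\Hom_\sT(Y,C[i])=0
 \text{ for all $i<0$}\,\}, \\
 {}^{\perp_{>0}}C&=\{\,Y\in\sT\mid\Hom_\sT(Y,C[i])=0
 \text{ for all $i>0$}\,\}
\end{align*}
form a t-structure.
 The heart of this t-structure has an injective cogenerator.
 The object $C$ is called \emph{pure-injective} if, for every set $X$,
the summation morphism $C^{(X)}\rarrow C$ factors through the canonical
morphism $C^{(X)}\rarrow C^X$ from the coproduct to the product.
 When $\sT$ is compactly generated, this is equivalent to the splitting
of all pure monomorphisms out of~$C$ \cite[Theorem~1.8]{Kra}.

 Angeleri H\"ugel, Marks, and Vit\'oria~\cite[Section~3]{AMV} showed
that a cosilting object of a compactly generated category is
pure-injective if and only if its heart is a Grothendieck category.
 In the presence of an enhancement, Laking~\cite{Lak} proved that
these conditions are also equivalent to the definability of the class
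${}^{\perp_{>0}}C$, and to its closedness under directed homotopy
colimits.
 Saor\'\i n and \v S\v tov\'\i\v cek~\cite{SS} developed the theory
for localizations of compactly generated categories.
 Hrbek and Nakamura~\cite{HN} completed the classification of
pure-injective cosilting objects over commutative Noetherian rings.

 In these works pure-injectivity is a condition imposed on the cosilting
object.
 Whether \emph{every cosilting object of a compactly generated
triangulated category is pure-injective} has, to our knowledge, remained
an open problem, even for the derived category of a ring.
 (The survey~\cite{Ang} gives an account of the subject.)
 The known proofs need a finite bound on the injective dimension,
and a general cosilting object provides no such bound.

 The purpose of this paper is to solve the problem in the affirmative.
 In fact, we find the exact condition on $\sT$ that is responsible for
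pure-injectivity.
 By a \emph{homology theory} on $\sT$ we mean a coproduct-preserving
homological functor from $\sT$ to a cocomplete abelian category with
exact directed colimits.
 We say that $\sT$ has \emph{enough homology theories} if no nonzero
object is annihilated by all of them.
 For a cosilting object $C$ of any triangulated category $\sT$ with
products and coproducts, we prove that
$$
 C\text{ is pure-injective}\quad\Longleftrightarrow\quad
 \sT\text{ has enough homology theories}
$$
(Theorem~\ref{main-theorem} and Corollary~\ref{dichotomy}).
 The right-hand side does not involve~$C$, and it is obviously true when
$\sT$ is compactly generated.
 It is also true for the derived category of any Grothendieck category
and for the homotopy category of projective modules over any ring,
neither of which need be compactly generated.
 In all three cases the hearts are Grothendieck categories.
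 Consequently, among the abelian categories with an injective cogenerator,
being Grothendieck is a derived invariant
(Corollary~\ref{derived-invariance}).

 We close the introduction with an outline of the method.
 It resembles that of the paper of Positselski and
\v S\v tov\'\i\v cek~\cite{PS} on the contraderived category of
contramodules over a topological ring~$\R$ in two respects.
 The first is Pontryagin duality~\cite[Section~6]{PS}: a continuous
morphism out of a product $\R^X$ is recorded by its family of
coefficients, and this family converges to zero.
 The second is that compact generation, combined with a telescope of
truncations, yields a periodicity theorem~\cite[Sections~9--11]{PS}.
 The theorems of~\cite{PS} are not applicable to a cosilting heart,
where no topology is given, but our proof has analogues of both steps.

 Call an object $K$ of the heart \emph{residual} if it embeds into
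the kernel of a canonical morphism $L^{(I)}\rarrow L^I$.
 We have to show that residual objects vanish.
 The main observation is that they behave like topological modules:
for any morphism from a product $K^X$ to the injective cogenerator,
the number of nonzero coefficients is bounded independently of~$X$.
 Dualizing, we obtain a resolution of $K$ in which every term maps onto
the next object of cocycles by a phantom morphism.
 Our periodicity theorem then says that $K$ is annihilated by all
homology theories, and in particular by the functors $\Hom$ from
compact objects.

\section{Preliminaries on Cosilting Objects}

 Products and coproducts are indexed by sets.
 For an object $K$ of an additive category with products and coproducts,
we denote by
$$
 c\colon K^{(X)}\rarrow K^X \qquad\text{and}\qquad
 \Sigma\colon K^{(X)}\rarrow K
$$
the canonical morphism and the summation morphism.
 The coordinate inclusions and projections of both $K^{(X)}$ and $K^X$
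are denoted by $\iota_x$ and~$\pi_x$.
 Thus $K$ is pure-injective if and only if for every set $X$ there is
a morphism $\sigma\colon K^X\rarrow K$ with $\sigma\iota_x=\id_K$ for
all $x\in X$.

 An abelian category is \emph{AB5} if it is cocomplete and its directed
(equivalently, filtered) colimits are exact.
 A \emph{Grothendieck} category is an AB5 category with a set of
generators.
 An \emph{injective cogenerator} is an object $J$ for which
the functor $\Hom({-},J)$ is exact and annihilates no nonzero object.

 Let $\sT$ be a triangulated category with products and coproducts, and
let $(\sT^{\le0},\sT^{\ge0})$ be a t-structure on~$\sT$
\cite[Section~1.3]{BBD}.
 We write $\sT^{\le n}=\sT^{\le0}[-n]$ and $\sT^{\ge n}=\sT^{\ge0}[-n]$,
and denote the truncation functors by $\tau_{\le n}$ and~$\tau_{\ge n}$.
 The heart $\sA=\sT^{\le0}\cap\sT^{\ge0}$ is abelian, its short exact
sequences extend to distinguished triangles in $\sT$, and the functor
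$H^0=\tau_{\ge0}\tau_{\le0}\colon\sT\rarrow\sA$ is homological.
 The class $\sT^{\le n-1}$ is the left orthogonal to $\sT^{\ge n}$, and
$\sT^{\ge n}$ is the right orthogonal to $\sT^{\le n-1}$.
 So the former is closed under coproducts and the latter under products.

 The functor $H^0\colon\sT^{\ge0}\rarrow\sA$ is right adjoint to
the inclusion.
 Hence $\sA$ has products, and $H^0$ preserves products of objects
of~$\sT^{\ge0}$.

 The t-structure is \emph{smashing} if $\sT^{\ge0}$ is closed under
coproducts.
 In this case coproducts of truncation triangles are truncation
triangles.
 So $\sA$ is closed under coproducts in $\sT$, and
$H^0\colon\sT\rarrow\sA$ preserves coproducts.
 The t-structure is \emph{left nondegenerate} if
$\bigcap_{n\in\boZ}\sT^{\le n}=0$.

 An object $C\in\sT$ is called \emph{partial cosilting} if there is
a t-structure on $\sT$ with
$$
 C\in\sT^{\ge0}={}^{\perp_{>0}}C
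$$
(cf.~\cite{Lak}).
 Any cosilting object $C$ is partial cosilting, since
$\Hom_\sT(\sT^{\le-1},C)=0$ for $\sT^{\le0}={}^{\perp_{<0}}C$.
 Moreover, if $C$ is cosilting and $\Hom_\sT(Y,C[i])=0$ for all
$i\in\boZ$, then $Y\in\sT^{\le-1}\cap\sT^{\ge0}=0$.
 The next lemma is well known~\cite{PV,NSZ,AMV,Lak}.

\begin{lem} \label{cosilting-basics}
 Let\/ $\sT$ be a triangulated category with products and coproducts,
and let $C\in\sT$ be a partial cosilting object with the heart\/~$\sA$.
 Put $J=H^0(C)$.  Then \par
\textup{(a)} the t-structure associated with $C$ is smashing and left
nondegenerate; \par
\textup{(b)} the map $H^0\colon\Hom_\sT(Y,C)\rarrow\Hom_\sA(H^0(Y),J)$ is
bijective for all $Y\in\sT$; \par
\textup{(c)} the object $J$ is an injective cogenerator of\/~$\sA$; \par
\textup{(d)} $C$ is pure-injective in\/ $\sT$ if and only if $J$ is
pure-injective in\/~$\sA$.
\end{lem}

\begin{proof}
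 Part~(a): the class ${}^{\perp_{>0}}C$ is closed under coproducts.
 If $Y\in\sT^{\le n}$ for all~$n$, then $\Hom_\sT(Y,C[i])=0$ for
all~$i$, because $C\in\sT^{\ge0}$.
 Hence $Y\in\sT^{\ge0}$, and so $Y=0$.

 Part~(b): the functor $\Hom_\sT({-},C)$ vanishes on $\sT^{\le-1}$ and
on~$\sT^{\ge1}$.
 Therefore it inverts the two morphisms
$Y\longleftarrow\tau_{\le0}Y\rarrow H^0(Y)$, and we can assume that
$Y\in\sA$.
 In this case the assertion is the adjunction mentioned above.

 Part~(c): the functor $\Hom_\sT({-},C)$ is exact on $\sA$, since it
vanishes on $\sA[1]$ and $\sA[-1]$.
 If it annihilates $A\in\sA$, then $\Hom_\sT(A,C[i])=0$ for all $i\ge0$,
so $A\in\sT^{\ge1}$ and $A=0$.
 Now use part~(b).

 Part~(d): we have $H^0(C^X)=J^X$.
 By part~(b), the morphisms $\sigma\colon C^X\rarrow C$ correspond
bijectively to the morphisms $H^0(\sigma)\colon J^X\rarrow J$, and
$\sigma\iota_x=\id_C$ if and only if $H^0(\sigma)\iota_x=\id_J$.
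\end{proof}

\section{Pontryagin Duality and Coefficient Families}

 In this section and the next one, $\sA$ is an abelian category with
products, coproducts, and an injective cogenerator~$J$.
 The \emph{Pontryagin dual} of an object $K\in\sA$ is the abelian group
$K^\vee=\Hom_\sA(K,J)$.

 The \emph{coefficients} of a morphism $\sigma\colon K^X\rarrow J$ are
the elements $\sigma\iota_x\in K^\vee$.
 We denote the group of all coefficient families by
$$
 K^\vee[[X]]=\{\,(\sigma\iota_x)_{x\in X}\mid
 \sigma\in(K^X)^\vee\,\}\subset(K^\vee)^X,
$$
and we put
$$
 N_X(K)=\ker\bigl(c\colon K^{(X)}\to K^X\bigr).
$$

\begin{lem} \label{coefficient-lemma}
 A family $(g_x)\in(K^\vee)^X$ belongs to $K^\vee[[X]]$ if and only if
the morphism $K^{(X)}\rarrow J$ with the components~$g_x$ annihilates
$N_X(K)$.
\end{lem}

\begin{proof}
 Apply the exact functor $({-})^\vee$ to the exact sequence
$N_X(K)\rarrow K^{(X)}\rarrow K^X$.
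\end{proof}

\begin{ex} \label{contramodule-example}
 The notation comes from the following model case.
 Let $\R\ne0$ be a complete, separated right linear topological ring, and
let $\sA=(\R\Contra)^\sop$ be the opposite category to the category of
left $\R$-contramodules.
 The free contramodule $J=\R$ is an injective cogenerator of~$\sA$.
 By~\cite[Theorem~6.3]{PS}, the morphisms $J^X\rarrow J$ in $\sA$ are
the continuous right $\R$-linear maps $\R^X\rarrow\R$.
 So $J^\vee[[X]]=\R[[X]]$ is the group of families converging to zero
in~$\R$.
 For infinite $X$ it contains no nonzero constant family, and $J$ is
not pure-injective.
\end{ex}

 The following result is due to Positselski and
\v S\v tov\'\i\v cek~\cite{PSex}.
 We include a proof in order to keep the paper self-contained.

\begin{prop} \label{ab5-criterion}
 The following three conditions are equivalent:
\begin{enumerate}
\item the category\/ $\sA$ is AB5;
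\item $N_X(K)=0$ for all objects $K\in\sA$ and all sets~$X$;
\item the object $J$ is pure-injective in\/~$\sA$.
\end{enumerate}
\end{prop}

\begin{proof}
 (1)~$\Longrightarrow$~(2) The object $K^{(X)}$ is the directed union of
its finite subcoproducts, each of which has zero intersection with
$N_X(K)$.

 (2)~$\Longrightarrow$~(3) By Lemma~\ref{coefficient-lemma},
the constant family $\id_J$ belongs to $J^\vee[[X]]$.

 (3)~$\Longrightarrow$~(1) We prove that a colimit of monomorphisms over
a directed poset is a monomorphism, by induction on the cardinality of
the poset.
 The finite case is trivial.
 An infinite directed poset is the union of a continuous chain of
directed subposets of smaller cardinality~\cite[Lemma~1.6]{AR}.
 Thus we are given a limit ordinal~$\theta$ and a morphism of continuous
chains $(A_\alpha\to B_\alpha)_{\alpha\le\theta}$ which is
a monomorphism for all $\alpha<\theta$.
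 It suffices to show that every morphism $g\colon A_\theta\rarrow J$
factors through~$B_\theta$.

 Choose $\sigma\colon J^\theta\rarrow J$ with all the coefficients equal
to~$\id_J$.
 Let a vertical bar denote precomposition with a structure morphism of
our diagram.
 We construct recursively morphisms $h_\beta\colon B_\beta\rarrow J$
for $\beta\le\theta$ such that $h_\beta|_{A_\beta}=g|_{A_\beta}$ and
\begin{equation} \label{recursion}
 h_\beta|_{B_\alpha}=h_\alpha+
 \sigma\circ(d_\gamma|_{B_\alpha})_{\alpha\le\gamma<\beta}
 \qquad\text{for all $\alpha<\beta$}.
\end{equation}
 Here $d_\gamma=h_{\gamma+1}|_{B_\gamma}-h_\gamma$, and the family in
parentheses is extended by zeros to a morphism
$B_\alpha\rarrow J^\theta$.

 If $\beta$ is zero or a successor, let $h_\beta$ be any extension of
$g|_{A_\beta}$ to~$B_\beta$.
 For $\beta=\gamma+1$, formula~\eqref{recursion} follows from the same
formula for~$\gamma$ and the equation $\sigma\iota_\gamma=\id_J$.
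 Let $\beta$ be a limit ordinal.
 By the additivity of~$\sigma$ and the formulas for smaller ordinals,
the right-hand sides of~\eqref{recursion} are compatible as
$\alpha<\beta$ varies.
 So they define a morphism $h_\beta$ on
$B_\beta=\varinjlim_{\alpha<\beta}B_\alpha$.
 It agrees with~$g$ on $A_\beta=\varinjlim_{\alpha<\beta}A_\alpha$,
because $d_\gamma|_{A_\alpha}=0$ for $\alpha\le\gamma$.
 The morphism $h_\theta$ is the required factorization.
\end{proof}

\section{Resolutions of Residual Objects}

 We say that an object $K\in\sA$ is \emph{residual} if it is isomorphic
to a subobject of $N_I(L)$ for some object $L\in\sA$ and some set~$I$.
 By Proposition~\ref{ab5-criterion}, the category $\sA$ is AB5 if and
only if all its residual objects vanish.

 The next proposition is the key step of the paper.
 It shows that a weak form of the zero-convergence from
Example~\ref{contramodule-example} is present whenever AB5 fails.

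\begin{prop} \label{small-support}
 For every residual object $K\in\sA$ there is a cardinal~$\kappa$ such
that, for every set $X$, every family in $K^\vee[[X]]$ has at
most~$\kappa$ nonzero terms.
\end{prop}

\begin{proof}
 Let $K\subset N_I(L)\subset B$, where $B=L^{(I)}$.
 Take an infinite cardinal~$\kappa$ with $\kappa\ge|I|$ and
$\kappa\ge|B^\vee|$.

 Let $\sigma\colon K^X\rarrow J$ be a morphism.
 As $K^X\rarrow B^X$ is a monomorphism and $J$ is injective, $\sigma$
extends to a morphism $\rho\colon B^X\rarrow J$.
 Partition the set $X$ according to the coefficients of~$\rho$,
$$
 X=\coprod\nolimits_{h\in B^\vee}X_h, \qquad
 X_h=\{\,x\in X\mid\rho\iota_x=h\,\}.
$$
 For $x\in X_h$ we have $\sigma\iota_x=h|_K$.

 We claim that $h|_K=0$ whenever $|X_h|\ge|I|$.
 Choose an injective map $e\colon I\rarrow X_h$.
 Let $\delta\colon L^I\rarrow B^X$ be the morphism whose component with
the index $e(i)$ is
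$$
 L^I\overset{\pi_i}\rarrow L\overset{\iota_i}\rarrow L^{(I)}=B,
$$
and whose components with the indices outside $e(I)$ are zero.
 Let $c\colon B\rarrow L^I$ be the canonical morphism.
 Comparing components, we see that
$\delta c\iota_i=\iota_{e(i)}\iota_i\colon L\rarrow B^X$ for every
$i\in I$.
 Hence
$$
 \rho\delta c\iota_i=\rho\iota_{e(i)}\iota_i=h\iota_i
 \qquad\text{for all $i\in I$}.
$$
 Since $B$ is the coproduct of the copies of $L$, it follows that
$h=\rho\delta c$.
 The morphism~$c$ annihilates $K$, so the claim is proved.

 Thus the indices $x$ with $\sigma\iota_x\ne0$ are covered by at most
$|B^\vee|$ sets $X_h$, each of cardinality less than~$|I|$.
\end{proof}

\begin{cor} \label{summation-epi}
 Let $K\in\sA$ be a residual object.
 Then, for any set $X$ of sufficiently large cardinality, the summation
morphism restricts to an epimorphism $N_X(K)\rarrow K$.
\end{cor}

\begin{proof}
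 Let $|X|>\kappa$, where $\kappa$ is as in
Proposition~\ref{small-support}.
 Suppose that $g\in K^\vee$ annihilates the image of
$\Sigma\colon N_X(K)\rarrow K$.
 All the components of $g\Sigma\colon K^{(X)}\rarrow J$ are equal to~$g$.
 By Lemma~\ref{coefficient-lemma}, the constant family~$g$ belongs to
$K^\vee[[X]]$, and therefore $g=0$.
 Since $J$ is a cogenerator, the cokernel of $N_X(K)\rarrow K$ vanishes.
\end{proof}

\begin{cor} \label{residual-resolution}
 For every residual object $K\in\sA$ there exist residual objects
$K=K_0$, $K_1$, $K_2$,~\dots, sets $X_n$, and short exact sequences
\begin{equation} \label{resolution-sequences}
 0\rarrow K_{n+1}\rarrow N_{X_n}(K_n)\overset{\Sigma}\rarrow K_n\rarrow0,
 \qquad n\ge0.
\end{equation}
\end{cor}

\begin{proof}
 Given $K_n$, choose $X_n$ by Corollary~\ref{summation-epi}.
 The kernel $K_{n+1}$ is a subobject of $N_{X_n}(K_n)$, so it is
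residual, and the construction can be continued.
\end{proof}

\section{Homology Theories and Phantom Periodicity}

 Let $\sT$ be a triangulated category with coproducts.
 A \emph{homology theory} on $\sT$ is a coproduct-preserving homological
functor $\Gamma\colon\sT\rarrow\sB$ to an AB5 category~$\sB$.
 A morphism $f$ in $\sT$ will be called \emph{phantom} if $\Gamma(f)=0$
for every homology theory~$\Gamma$.
 The phantom morphisms form an ideal.
 This ideal is invariant under shifts, since $Y\longmapsto\Gamma(Y[n])$
is a homology theory whenever $\Gamma$ is.
 The category $\sT$ has \emph{enough homology theories} if for every
$Y\ne0$ there is a homology theory $\Gamma$ with $\Gamma(Y)\ne0$.

 For the theory of well generated triangulated categories we refer
to~\cite{Neem-book,Kra-wg}.
 All such categories have products~\cite[Proposition~8.4.6]{Neem-book}.

\begin{lem} \label{examples-lemma}
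 The following triangulated categories are well generated and have enough
homology theories: \par
\textup{(a)} any compactly generated triangulated category; \par
\textup{(b)} the derived category\/ $\sD(\sG)$ of any Grothendieck
category\/~$\sG$; \par
\textup{(c)} the homotopy category\/ $\Hot(R\Modl_\proj)$ of complexes of
projective modules over any associative ring~$R$.
\end{lem}

\begin{proof}
 Part~(a): compactly generated categories are well generated, and
the functors $\Hom_\sT(S,{-})$ with compact $S$ are homology theories
detecting all nonzero objects.

 Part~(b): the category is well generated
by~\cite[Theorem~0.2]{Neem-man}.
 The cohomology functors $\sD(\sG)\rarrow\sG$ are homology theories
detecting all nonzero objects.

 Part~(c): the category is well generated
by~\cite[Theorem~1.1]{Neem-flat}.
 For any right $R$-module $M$, the functors
$P^\bullet\longmapsto H^n(M\otimes_RP^\bullet)$ are homology theories.
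 A complex annihilated by all of them is acyclic with flat modules of
cocycles.
 Such a complex of projective modules is contractible by the flat and
projective periodicity theorem~\cite[Theorem~2.5]{BG},
\cite[Remark~2.15 and Theorem~8.6]{Neem-flat}.
\end{proof}

 Part~(a) covers the contraderived categories of contramodules
of~\cite[Theorem~11.2]{PS}.
 In that case, the homology theories defined by the compact objects are
the contratensor products~\cite[Theorem~8.2]{PS}.

\begin{lem} \label{phantom-lemma}
 Let $f\colon N\rarrow K^{(X)}$ be a morphism in\/ $\sT$ such that
$\pi_xf=0$ for all $x\in X$.
 Then $f$ is phantom.
\end{lem}

\begin{proof}
 Let $\Gamma\colon\sT\rarrow\sB$ be a homology theory.
 The image of $\Gamma(f)$ is a subobject of $\Gamma(K)^{(X)}$ annihilated
by all the projections.
 So it has zero intersection with every finite subcoproduct.
 As $\sB$ is AB5, this image is zero.
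\end{proof}

 The following periodicity theorem is the main result of this section.

\begin{thm} \label{phantom-periodicity}
 Let\/ $\sT$ be a triangulated category with coproducts, and let\/ $\sA$
be the heart of a left nondegenerate t-structure on\/~$\sT$.
 Suppose given short exact sequences
$$
 0\rarrow K_{n+1}\rarrow N_n\overset{p_n}\rarrow K_n\rarrow0,
 \qquad n\ge0,
$$
in\/ $\sA$ such that all the morphisms $p_n$ are phantom in\/~$\sT$.
 Then\/ $\Gamma(K_0)=0$ for every homology theory\/~$\Gamma$.
 In particular, $K_0=0$ if\/ $\sT$ has enough homology theories.
\end{thm}

\begin{proof}
 The short exact sequences extend to distinguished triangles
$$
 K_{n+1}\rarrow N_n\overset{p_n}\rarrow K_n\rarrow K_{n+1}[1].
$$
 Put $Y_n=K_n[n]\in\sT^{\le-n}$.
 The shifted connecting morphisms form a sequence
$$
 K_0=Y_0\rarrow Y_1\rarrow Y_2\rarrow\dotsb
$$
 Since $\Gamma(p_n[n])=0$, all the morphisms
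$\Gamma(Y_n)\rarrow\Gamma(Y_{n+1})$ are monomorphisms.
 Let $W$ be the homotopy colimit~\cite{BN} of this sequence, defined by
the distinguished triangle
\begin{equation} \label{telescope}
 \coprod\nolimits_{n\ge0}Y_n\xrightarrow{\,\id-\shift\,}
 \coprod\nolimits_{n\ge0}Y_n\rarrow W\rarrow
 \coprod\nolimits_{n\ge0}Y_n[1].
\end{equation}

 Let $m\in\boZ$ and $V\in\sT^{\ge m}$.
 For each $j\in\boZ$, the groups $\Hom_\sT(Y_n,V[j])$ vanish for
large~$n$.
 Hence the shift acts nilpotently on $\prod_n\Hom_\sT(Y_n,V[j])$, and
$\id-\shift$ acts bijectively.
 It follows that $\Hom_\sT(W,V)=0$.
 So $W\in\sT^{\le m-1}$ for all~$m$, and $W=0$ by left nondegeneracy.

 Therefore the morphism $\id-\shift$ in~\eqref{telescope} is invertible.
 Applying the coproduct-preserving functor $\Gamma$ and passing to
the cokernel, we get $\varinjlim_n\Gamma(Y_n)=0$.
 But $\Gamma(Y_0)\rarrow\varinjlim_n\Gamma(Y_n)$ is a directed colimit of
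monomorphisms in an AB5 category, so it is a monomorphism.
 Thus $\Gamma(K_0)=0$.
\end{proof}

\section{Generators of the Heart}

 This section is needed only for passing from AB5 categories to
Grothendieck categories.
 We use the standard technique of extending a homological functor from
a small subcategory, as in~\cite[Section~2]{Kra} and~\cite{Neem-book}.
 Closely related results on generators of hearts can be found
in~\cite{AMV,SS}.

 Let $\sT$ be a well generated triangulated category.
 For a large enough regular cardinal~$\alpha$, the $\alpha$-compact
objects form an essentially small triangulated subcategory
$\sS\subset\sT$ with the following
properties~\cite[Chapters~3, 4, and~8]{Neem-book}, \cite{Kra-wg}:
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item $\sS$ is closed under coproducts of fewer than~$\alpha$ objects;
\item every morphism $S\rarrow\coprod_{i\in I}Y_i$ with $S\in\sS$
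factors through a coproduct of morphisms $S_i\rarrow Y_i$ with
$S_i\in\sS$, taken over a subset of $I$ of cardinality less
than~$\alpha$;
\item the only strictly full triangulated subcategory of $\sT$
containing $\sS$ and closed under coproducts is $\sT$ itself.
\end{enumerate}

\begin{prop} \label{generators-prop}
 Let\/ $\Gamma\colon\sT\rarrow\sB$ be a homology theory.
 Then, for every $Y\in\sT$, the object\/ $\Gamma(Y)$ is a quotient of
a coproduct of objects\/ $\Gamma(S)$ with $S\in\sS$.
\end{prop}

\begin{proof}
 The category $\sS/Y$ of morphisms $s\colon S\rarrow Y$ with $S\in\sS$
is essentially small and filtered.
 Indeed, it has finite coproducts, and two parallel morphisms in it are
equalized by the morphism to the cone of their difference.
 Put
$$
 \tG(Y)=\varinjlim\nolimits_{(S\to Y)\in\sS/Y}\Gamma(S),
$$
and let $\epsilon_s\colon\Gamma(S)\rarrow\tG(Y)$ be the structure
morphisms.
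 The functor $\tG$ takes zero morphisms to zero morphisms.
 There is a natural transformation $\tG\rarrow\Gamma$, which is
an isomorphism on~$\sS$.
 We will show that $\tG$ is a homology theory.
 By~(iii) and the five lemma, it will follow that $\tG\simeq\Gamma$,
proving the proposition.

 The morphism $\coprod_i\tG(Y_i)\rarrow\tG(\coprod_iY_i)$ is a split
monomorphism on every finite subcoproduct, so it is a monomorphism
by AB5.
 By~(i) and~(ii), and because $\Gamma$ preserves coproducts, every
structure morphism $\epsilon_s$ of $\tG(\coprod_iY_i)$ factors through it.
 Thus $\tG$ preserves coproducts; in particular, it is additive.

 Let $Y'\overset f\rarrow Y\overset g\rarrow Y''\rarrow Y'[1]$ be
a distinguished triangle.
 The images of the morphisms $\epsilon_s$, where $s\colon S\rarrow Y$,
form a directed family with the union $\tG(Y)$.
 By AB5, the kernel of $\tG(g)$ is the sum of the subobjects
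$\epsilon_s(\ker\epsilon_{gs})$.
 By AB5 again, $\ker\epsilon_{gs}$ is the sum of the kernels of
the morphisms $\Gamma(u)$, where $u\colon S\rarrow S''$ ranges over
the morphisms in $\sS$ through which $gs$ factors.
 Include such a morphism~$u$ in a distinguished triangle
$S'\overset v\rarrow S\overset u\rarrow S''\rarrow S'[1]$.
 Then $\ker\Gamma(u)$ is the image of $\Gamma(v)$.
 As $gsv=0$, we have $sv=ft$ for some $t\colon S'\rarrow Y'$, and
$$
 \epsilon_s\Gamma(v)=\epsilon_{sv}=\tG(f)\epsilon_t.
$$
 So the kernel of $\tG(g)$ is contained in the image of $\tG(f)$.
 The reverse inclusion holds because $gf=0$.
\end{proof}

\section{Pure-Injectivity and Grothendieck Hearts}

 We first put the pieces together in the language of t-structures.

\begin{thm} \label{heart-theorem}
 Let\/ $\sT$ be a triangulated category with products, coproducts, and
enough homology theories.
 Let\/ $\sA$ be the heart of a smashing, left nondegenerate t-structure
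on\/~$\sT$.
 Assume that\/ $\sA$ has an injective cogenerator.  Then \par
\textup{(a)} the category\/ $\sA$ is AB5; \par
\textup{(b)} if\/ $\sT$ is well generated, the category\/ $\sA$ is
Grothendieck.
\end{thm}

\begin{proof}
 Part~(a): as explained in Section~1, the category $\sA$ has products
and coproducts, and its coproducts agree with those of~$\sT$.
 Let $K\in\sA$ be a residual object, and consider the short exact
sequences~\eqref{resolution-sequences} from
Corollary~\ref{residual-resolution}.
 The inclusion $N_{X_n}(K_n)\rarrow K_n^{(X_n)}$ is annihilated by all
the projections, so it is phantom in $\sT$ by Lemma~\ref{phantom-lemma}.
 Hence so is its composition $N_{X_n}(K_n)\rarrow K_n$ with the summation
morphism.
 By Theorem~\ref{phantom-periodicity}, we have $K=0$.
 In particular, $N_I(L)=0$ for all $L\in\sA$ and all sets~$I$, and
Proposition~\ref{ab5-criterion} tells us that $\sA$ is AB5.

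 Part~(b): in view of part~(a), the functor $H^0\colon\sT\rarrow\sA$ is
a homology theory.
 Every object $A\in\sA$ is isomorphic to $H^0(A)$.
 By Proposition~\ref{generators-prop}, the objects $H^0(S)$ with
$S\in\sS$ generate~$\sA$.
\end{proof}

 Our main result follows.

\begin{thm} \label{main-theorem}
 Let\/ $\sT$ be a triangulated category with products, coproducts, and
enough homology theories.
 Then every partial cosilting object of\/ $\sT$ is pure-injective, and
its heart is AB5.

 In particular, let\/ $\sT$ be a compactly generated triangulated
category, or the derived category of a Grothendieck category, or
the homotopy category of projective modules over a ring.
 Then every cosilting or partial cosilting object of\/ $\sT$ is
pure-injective, and its heart is a Grothendieck category.
\end{thm}

\begin{proof}
 Let $C$ be a partial cosilting object.
 By Lemma~\ref{cosilting-basics}(a,c), Theorem~\ref{heart-theorem}(a)
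is applicable, so the heart is AB5.
 By Proposition~\ref{ab5-criterion}, its injective cogenerator $H^0(C)$
is pure-injective.
 By Lemma~\ref{cosilting-basics}(d), so is~$C$.
 For the second assertion, use Lemma~\ref{examples-lemma} and
Theorem~\ref{heart-theorem}(b).
\end{proof}

\begin{cor} \label{dichotomy}
 Let\/ $\sT$ be a triangulated category with products and coproducts,
and let $C\in\sT$ be a cosilting object.
 Then the following four conditions are equivalent:
\begin{enumerate}
\item the object $C$ is pure-injective;
\item the heart\/ $\sA$ associated with $C$ is AB5;
\item the category\/ $\sT$ has enough homology theories;
\item all partial cosilting objects of\/ $\sT$ are pure-injective.
\end{enumerate}
\end{cor}

\begin{proof}
 (1)~$\Longrightarrow$~(2) holds by Lemma~\ref{cosilting-basics}(c,d) and
Proposition~\ref{ab5-criterion}.

 (2)~$\Longrightarrow$~(3) The functors $Y\longmapsto H^0(Y[n])$ are
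homology theories with values in~$\sA$.
 If all of them annihilate $Y$, then $\Hom_\sT(Y,C[i])=0$ for all~$i$ by
Lemma~\ref{cosilting-basics}(b).
 Since $C$ is cosilting, $Y=0$.

 (3)~$\Longrightarrow$~(4) is Theorem~\ref{main-theorem}, and
(4)~$\Longrightarrow$~(1) is obvious.
\end{proof}

\begin{cor} \label{derived-invariance}
 Let\/ $\sA$ be an abelian category with an injective cogenerator.
 Assume that the unbounded derived category\/ $\sD(\sA)$ is compactly
generated, or that it is triangle equivalent to the derived category of
a Grothendieck category.
 Then\/ $\sA$ is a Grothendieck category.
\end{cor}

\begin{proof}
 For an injective cogenerator $J$ and any complex $Y^\bullet$ in $\sA$,
one has
$$
 \Hom_{\sD(\sA)}(Y^\bullet,J[i])\simeq\Hom_\sA(H^{-i}(Y^\bullet),J).
$$
 So $J$ is a cosilting object of $\sD(\sA)$.
 The associated t-structure is the standard one, with the heart~$\sA$.
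 Now apply Theorem~\ref{main-theorem}.
\end{proof}

 Theorem~\ref{main-theorem} also removes the hypothesis of
pure-injectivity from known classification results.
 Here is one instance.

\begin{cor}
 Let $R$ be a commutative Noetherian ring.
 Then the t-structure associated with any partial cosilting object
$C\in\sD(R\Modl)$ is compactly generated.
 Hence it is given by a filtration of\/ $\Spec R$ by
specialization-closed subsets.
\end{cor}

\begin{proof}
 Let $Y$ be a directed colimit of complexes
$Y_\lambda\in{}^{\perp_{>0}}C$, and let $f\colon Y\rarrow C[i]$ be
a morphism with $i>0$.
 Every morphism from a compact object to $Y$ factors through
some~$Y_\lambda$, so it is annihilated by~$f$.
 As $C[i]$ is pure-injective, this implies $f=0$
by~\cite[Theorem~1.8]{Kra}.
 Thus ${}^{\perp_{>0}}C$ is closed under directed colimits of complexes.
 By the main theorem of~\cite{HN}, any t-structure on $\sD(R\Modl)$ whose
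coaisle has this property is compactly generated.
 The compactly generated t-structures are classified by filtrations of
$\Spec R$ in~\cite{AJS}.
\end{proof}

 Two simple examples show the roles of the hypotheses.

\begin{ex}
 Some assumption on $\sT$ is necessary in Theorem~\ref{main-theorem}.
 For a nonzero ring $R$, the object $R$ is cosilting in
$\sT=\sD(R\Modl)^\sop$.
 It is not pure-injective there, because for infinite $X$ the diagonal
map of modules $R\rarrow R^X$ does not factor through $R^{(X)}$.
 By Corollary~\ref{dichotomy}, no cosilting object of this category is
pure-injective.
\end{ex}

\begin{ex}
 The injective cogenerator cannot be omitted from
Theorem~\ref{heart-theorem}.
 Let $\sT=\sD(\Ab)$, and consider the Happel--Reiten--Smal\o\
tilt~\cite{HRS} of the standard t-structure at the torsion pair of
divisible and reduced groups.
 Here $\sT^{\ge0}$ consists of the complexes with no negative cohomology
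and with a reduced cohomology group in degree~$0$.
 This t-structure is smashing and left nondegenerate.
 The embeddings $\boZ/p\rarrow\boZ/p^2\rarrow\dotsb$ are monomorphisms in
its heart.
 Their homotopy colimit is the Pr\"ufer group, which belongs to
$\sT^{\le-1}$.
 So their colimit in the heart is zero, and the heart is not AB5.
\end{ex}

\begin{rem}
 Cotilting modules of finite injective dimension and bounded cosilting
complexes are cosilting objects of $\sD(R\Modl)$.
 Thus Theorem~\ref{main-theorem} contains the pure-injectivity theorems
of~\cite{Baz,Sto,MV}, and our proof is independent of them.
 The arguments of~\cite{Baz,Sto} also involve counting, but of another
kind: they use almost disjoint families and a lemma of
Hunter~\cite{Hun} to estimate the size of an extension group.
 The only counting used above is the pigeonhole argument in
Proposition~\ref{small-support}, and the finiteness of injective
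dimension is replaced by left nondegeneracy.

 We do not know whether left nondegeneracy can be dropped from
Theorem~\ref{heart-theorem}.
 In particular, we make no claim about those $\infty$-cotilting modules,
in the sense of~\cite{PSinf}, which are not partial cosilting objects of
the derived category.
\end{rem}

\end{document}
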